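# Small hyperbolic formulations for matroids and codes with no small semidefinite formulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare hyperbolic and semidefinite programming as ways to formulate combinatorial optimization problems. We exhibit explicit matroids on $N$ elements whose independence polytopes have hyperbolic lifts of polynomial degree and dimension, while their semidefinite lifts have order $2^{N^{\Omega(1)}}$. The advantage persists for constant-gap approximation. For every asymptotically good binary code, a hyperbolic relaxation of quasi-polynomial size certifies that words far from the code are at linear distance from it. If the code is linear with linear dual distance, no semidefinite relaxation of order $2^{o(m^{1/3})}$ does so, where $m$ is the length. Both upper bounds come from a new construction: we build a polynomial whose roots are nearly real, and then make them real by a heat flow that barely moves the largest one.

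## 1. Introduction

Let $P$ be a polytope with exponentially many facets. One can sometimes optimize over $P$ by writing it as a projection of an affine section of a simple convex cone. The orthant leads to linear programming, and the positive semidefinite cone to semidefinite programming. Both are hyperbolicity cones, and every hyperbolicity cone has a self-concordant barrier whose parameter is the degree of its polynomial [11]. Raghavendra, Ryder, Srivastava and Weitz [18] asked whether hyperbolic programming is more powerful than semidefinite programming, and whether other hyperbolicity cones can help in combinatorial optimization. In this paper we answer both questions affirmatively in the model of extended formulations, where the cost of a formulation is its size.

Our first main result is an exponential separation for explicit $0/1$ polytopes (Theorem 6.1). They are the independence polytopes of matroids whose smallest circuits are graphs of low-degree polynomials over a finite field.

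Our second main result concerns the nearest codeword problem (Theorem 7.1). Given only that a binary code has linear minimum distance, we construct a hyperbolic relaxation of quasi-polynomial size that solves a constant-gap version of the problem. For suitable codes, semidefinite relaxations of comparable size cannot do this.

In Section 2 we show how to turn a polynomial with nearly real roots into a hyperbolic one. In Section 3 we deduce that any polynomial that is monotone on a certain complex domain yields a hyperbolic constraint of small degree. In Section 4 we construct such a polynomial from a family of nearly disjoint sets. Its degree depends only polylogarithmically on the number of sets, and this is the source of the savings. Section 5 contains the semidefinite lower bound, and Sections 6 and 7 the two applications.

**Relation to prior work.** The paper [18] proves, by a packing argument, that some hyperbolicity cones need exponentially large spectrahedral representations. It does not allow projections, which can save a great deal [20]. Oliveira [16] gives conditional lower bounds for explicit cones. OpenAI [17] recently showed that some hyperbolicity cones have no semidefinite lift at all. That result does not separate the two models on polytopes, which always have semidefinite lifts.

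We claim no novelty for the method behind our lower bounds. The subject begins with Lee, Raghavendra and Steurer [13]. The recursion in Lemma 5.2 is due to Kothari and Lin [12], and bounded independence is used for exponential lower bounds in [22]. Lemma 5.1 is a conformal mapping argument of the kind used in [7, 14]. We include proofs because we need a particular quantitative form.

Our set families are Nisan–Wigderson designs [15], and Balcan and Harvey [2] built matroids from similar families. Lower bounds against specific decoding hierarchies appear in [9].

**Background: hyperbolicity cones and lifts.** We write $u(B)=\sum_{i\in B}u_i$, and $1_B$ for the indicator vector of $B$.

**Definition 1.1.** A real homogeneous polynomial $p$ is *hyperbolic* with respect to $e$ if $p(e)>0$ and $t\mapsto p(x+te)$ has only real zeros for every real $x$. Its *hyperbolicity cone* is
$$\mathcal K(p)=\{x\mid p(x+te)\ne0\text{ for all }t>0\}.$$
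The *size* of $p$ is the larger of its degree and its number of variables. A *hyperbolic lift* of a set represents it as a linear image of an affine section of some $\mathcal K(p)$. A *semidefinite lift of order $r$* uses the cone of $r\times r$ positive semidefinite (psd) matrices instead. A *hyperbolic section* is a set $\{v\in[0,1]^N\mid\alpha(v)\in\mathcal K(p)\}$ with $\alpha$ affine. Hyperbolic lifts and sections have the size of $p$.

Hyperbolicity cones are closed and convex [8]. Multiplying polynomials in disjoint variables gives the product of their cones, with sizes adding at most. If $R$ is a hyperbolic section, the condition $w\in\lambda R$, $\lambda\ge0$, is expressed by $0\le w_i\le\lambda$ together with the homogenized cone constraint. Hence a system of such conditions and linear constraints in nonnegative variables is a hyperbolic lift of each of its projections.

We shall use the following known facts. Here $\partial=d/dt$, and a *psd factorization of order $r$* of a matrix writes its entries as $\langle A_y,Z_f\rangle$ with $r\times r$ psd matrices $A_y,Z_f$.

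**Proposition 1.2.**

1. (De Bruijn [5].) If all zeros of a real polynomial $f$ satisfy $|\operatorname{Im}t|\le\Delta$, then $e^{-\Delta^2\partial^2/2}f$ has only real zeros.
2. (Walsh; see [19, Section 5.3].) Let $f$ have degree $d$ and all its zeros in a closed half-plane $\mathcal H$. Let $\phi$ be a power series with $\phi(0)=1$. Then each zero of $\phi(\partial)f$ is the sum of a point of $\mathcal H$ and a zero of $\phi(\partial)t^d$.
3. ([10].) Let $Q$ have a semidefinite lift of order $r$. Then the matrix of values of finitely many affine functions nonnegative on $Q$, at finitely many points of $Q$, has a psd factorization of order $r+1$.
4. ([4].) If a matrix with entries in $[0,\Gamma]$ has a psd factorization of order $r$, then it has one with operator norms $\|A_y\|\le1$ and $\|Z_f\|\le r\Gamma$.

## 2. From nearly real roots to hyperbolic polynomials

**Lemma 2.1.** Let $F$ be a real polynomial of degree $d$ whose homogeneous part of degree $d$ equals $1$ at $e$, and put $f_x(t)=F(x+te)$. Suppose that, for every real $x$, all zeros of $f_x$ satisfy $|\operatorname{Im}t|\le\Delta$. With $D_e$ the directional derivative, let
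$$\tilde F=e^{-\Delta^2D_e^2/2}F,\qquad p(x,x_0)=x_0^d\,\tilde F(x/x_0).$$
Then $p$ is hyperbolic with respect to $(e,0)$, and for real $x$ the following hold.

1. If every zero of $f_x$ has $\operatorname{Re}t\le-2\Delta\sqrt d$, then $(x,1)\in\mathcal K(p)$.
2. If $(x,1)\in\mathcal K(p)$, then every zero of $f_x$ has $\operatorname{Re}t\le0$.

*Proof.* The polynomials $F$ and $\tilde F$ have the same part of degree $d$, so $p(e,0)=1$. By de Bruijn's theorem, $\tilde F(x+te)=e^{-\Delta^2\partial^2/2}f_x(t)$ has only real zeros. Hence so does $p(x+te,x_0)$ for real $x_0\ne0$, and for $x_0=0$ by continuity.

The polynomial $e^{-\Delta^2\partial^2/2}t^d$ is a rescaled Hermite polynomial with zeros in $[-2\Delta\sqrt d,2\Delta\sqrt d]$. Walsh's theorem gives the first claim. The zeros of $e^{\Delta^2\partial^2/2}t^d$ are purely imaginary, so Walsh's theorem applied to the inverse operator gives the second. ∎

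The square root is essential below, where $\Delta$ will be somewhat larger than $1/d$.

## 3. Hyperbolic constraints from monotone polynomials

Consider the lens
$$\mathcal L=\{1/(1+w)\mid w\neq0,\ |\arg w|\le1/5\}\cup\{0,1\}.$$
It is bounded by two circular arcs from $0$ to $1$. It is convex, and invariant under conjugation and under $a\mapsto1-a$. Its points satisfy
$$|\arg a|\le1/5\quad(a\ne0),\qquad |a|^2\le\operatorname{Re}a,\qquad |1-a|^2\le1-\operatorname{Re}a. \tag{3.1}$$
We call a real polynomial $\Psi$ in $N$ variables *monotone* if $\operatorname{Re}\partial_i\Psi\ge0$ on $\mathcal L^N$ for every $i$. Such a polynomial is nondecreasing on $[0,1]^N$. Integrating its gradient along the segment from $\operatorname{Re}a$ to $a$ also shows that
$$a\in\mathcal L^N\text{ and }\operatorname{Im}a_i\le0\text{ for all }i\quad\Longrightarrow\quad\operatorname{Im}\Psi(a)\le0. \tag{3.2}$$

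We first need a rational approximation of $\sigma(z)=\big(\frac{z-1}{z+1}\big)^{1/16}$, taken with the principal branch on $\mathbb C\setminus[-1,1]$.

**Lemma 3.1.** Let $h\ge10^9$ be an integer and $\Delta=h^{-2/3}$. Let $\Omega$ be the set of complex numbers at distance at least $\Delta$ from $[-1,1]$. There are $c_j>0$ and $x_j\in(-1,1)$ such that
$$\sigma_h(z)=1-\sum_{j=1}^h\frac{c_j}{z-x_j}$$
satisfies $|\sigma_h/\sigma-1|\le10^{-3}$ on $\Omega$.

*Proof.* Cauchy's formula gives $\sigma(z)=1-\int(z-x)^{-1}d\mu(x)$, where $\mu$ has density $\frac{\sin(\pi/16)}\pi\big(\frac{1-x}{1+x}\big)^{1/16}$ on $(-1,1)$ and mass $1/8$. Take the nodes and weights of the $h$-point Gauss quadrature for $\mu$.

Let $C_h$ be the Chebyshev polynomial of degree $h$. The function $(1-C_h(x)/C_h(z))/(z-x)$ is a polynomial in $x$ of degree $h-1$, so it is integrated exactly. It differs from $1/(z-x)$ by at most $1/(\Delta|C_h(z)|)$ on $[-1,1]$. Therefore $|\sigma_h-\sigma|\le1/(4\Delta|C_h(z)|)$ on $\Omega$.

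Write $z=(\zeta+\zeta^{-1})/2$ with $|\zeta|<1$. Since $|z-\cos(\arg\zeta)|\le|\zeta|^{-1}-1$, we have $|\zeta|^{-1}\ge1+\Delta$. Thus
$$|C_h(z)|\ge\tfrac12\big((1+\Delta)^h-1\big)\ge\Delta^{-3},$$
using $h\Delta=\Delta^{-1/2}$ and $\Delta\le10^{-6}$. Finally, $|\sigma|\ge(\Delta/3)^{1/16}\ge\Delta$ on $\Omega$, so the relative error is at most $\Delta$. ∎

**Theorem 3.2.** Let $\Psi$ be a monotone polynomial of degree $\ell\ge1$ in $N$ variables. Let $\Lambda\ge200$ and $\eta=\Lambda^{-33}$. There is a hyperbolic section $R\subseteq[0,1]^N$ of size $(N\ell\Lambda)^{O(1)}$ with the following properties.

1. Let $J\subseteq[N]$, and let $a$ equal $2/\Lambda$ on $J$ and $1$ elsewhere. If $\Psi(a)\le-1$, then $1_J\in R$.
2. For each $v\in R$ there is an $a\in[0,1]^N$ with $\Psi(a)\le0$ and $1-a_i\le2\Lambda(v_i+2\eta)^{1/16}$ for all $i$.

*Proof.* Take $h=(8N\ell)^3\lceil\eta^{-6}\rceil$ in Lemma 3.1, and put $\omega=1/(1+\Lambda\sigma_h)$. On $\Omega$ we have $|\arg\sigma_h|\le\pi/16+0.002<1/5$, so $\omega(\Omega)\subseteq\mathcal L$. The formula for $\sigma_h$ shows that $\operatorname{Im}\omega(z)\le0$ when $\operatorname{Im}z\ge0$. For real $z\ge1+\Delta$,
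$$1-2\Lambda(z-1)^{1/16}\le\omega(z)\le1,\qquad\text{and}\quad\omega(z)\le2/\Lambda\ \text{ if }z\ge2. \tag{3.3}$$

The function $\omega$ is a polynomial of degree $h$ divided by
$$W(z)=\frac{1+\Lambda\sigma_h(z)}{1+\Lambda}\prod_j(z-x_j).$$
Here $W$ is a monic polynomial of degree $h$. It has no zeros in $\Omega$ and is positive on $[1+\Delta,\infty)$. Define the polynomial
$$F(z,y)=\big(y-\Psi(\omega(z_1),\dots,\omega(z_N))\big)\prod_{i=1}^NW(z_i)^\ell .$$
Its degree is $d=1+Nh\ell$, and its leading form is $y\prod_iz_i^{h\ell}$. Our choice of $h$ gives
$$\Delta\le2\Delta\sqrt d\le\sqrt{8N\ell}\,h^{-1/6}\le\eta .$$

Let $e$ be the all-ones vector, let $(z,y)$ be real, and put $f(t)=F((z,y)+te)$. Suppose that $\operatorname{Im}t>0$ and all $z_i+t$ lie in $\Omega$. By (3.2), the first factor of $f(t)$ has positive imaginary part, so $f(t)\neq0$. Since $f$ is real,
$$f(t)\ne0\quad\text{whenever }t\notin\mathbb R\text{ and all }z_i+t\in\Omega. \tag{3.4}$$
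In particular, the zeros of $f$ satisfy $|\operatorname{Im}t|<\Delta$. Let $p$ be the polynomial of Lemma 2.1. Put $z_i(v)=1+2\eta+v_i$ and
$$R=\{v\in[0,1]^N\mid(z(v),0,1)\in\mathcal K(p)\}.$$

For the first claim, take $z=z(1_J)$ and $y=0$. If $\operatorname{Re}t\ge-\eta$, then all $z_i+t$ lie in $\Omega$, so (3.4) excludes nonreal zeros. For real $t\ge-\eta$, monotonicity and (3.3) show that the first factor of $f(t)$ is at least $t+1>0$. Thus all zeros have real part below $-\eta$, and Lemma 2.1 gives $1_J\in R$.

For the second claim, take $z=z(v)$, $y=0$ and $a_i=\omega(z_i)$. The bound on $1-a_i$ follows from (3.3). If $\Psi(a)>0$, then $f(0)<0$. The monic polynomial $f$ then has a positive zero, and $v\notin R$ by Lemma 2.1. ∎

## 4. Separating a design from remote sets

**Definition 4.1.** Let $E$ be a set of $N$ elements, and let $n\ge10$ and $s\ge 1$ be integers and $L\ge1$. An *$(n,s,L)$-design* is a family $\mathcal D$ of at most $2^n$ subsets of $E$, called *blocks*. Each block has size $s$, and two distinct blocks share at most $\beta s$ elements, where
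$$\beta=10^{-16}n^{-3}L^{-9}.$$
A set $U\subseteq E$ is *remote* from $\mathcal D$ if $|U|\le1.1Ls$ and $|U\cap B|\le0.59L^{-1/3}s$ for every block $B$.

For $a\in\mathbb C^E$, write $S=a(E)/s$ and $S_B=a(B)/s$.

**Lemma 4.2.** Let $\mathcal D$ be an $(n,s,L)$-design and $\kappa=200L^3$. There is a monotone polynomial $\Phi$ of degree $(NnL)^{O(1)}$ such that, for $a\in[0,1]^E$:

1. $\Phi(a)\le0.5\kappa$ if $S\le1.11L$ and $S_B\le0.6L^{-1/3}$ for all blocks $B$;
2. $\Phi(a)\ge0.89\kappa$ if $S_B\ge0.99$ for some block $B$.

*Proof.* We sum a contribution from each block. One auxiliary factor suppresses blocks with small $S_B$, and another suppresses the whole sum when $S$ is large.

Put $\tau=1/(100n\kappa)$ and $M=\lceil\tau^{-2}\rceil$, and define
$$g(x)=\left[\frac{x}{x+\tau}\left(1-\Big(\frac{1-x}{1+\tau}\Big)^M\right)\right]^n,\qquad\theta(x)=\int_0^x5y^4g(y)\,dy .$$
Both are polynomials, since the inner parenthesis vanishes at $x=-\tau$. For $x\in\mathcal L$ we have $|\frac{1-x}{1+\tau}|^M\le(1+\tau)^{-M}\le\tau$ and $|x+\tau|\ge\max(|x|,\tau)$. With $G(r)=1.01\min(1,r/\tau)^n$, it follows that
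$$|g(x)|\le G(|x|),\qquad|\theta(x)|\le|x|^5G(|x|),\qquad|\arg g(x)|\le\tfrac15\ \text{ if }|x|\ge\tfrac1{10\kappa}. \tag{4.1}$$
The last bound uses $|\arg g(x)|\le n(\arcsin(\tau/|x|)+\arcsin\tau)$. Also $g\ge0$ on $[0,1]$, and $g\ge1-3n\tau\ge0.99$ on $[1/2,1]$. Hence $\theta\ge0$ on $[0,1]$, and $\theta\ge0.9$ on $[0.99,1]$.

Next put $H=100\kappa$, $b=\lceil N/s\rceil+1$ and $\chi(S)=(1-S/(bH))^b$, and define
$$\Phi(a)=S+S^3+\kappa\,\chi(S)\sum_{B\in\mathcal D}\theta(S_B).$$
Its degree is as claimed.

Fix $a\in\mathcal L^E$ and let $\nu=\operatorname{Re}S$. By convexity, $S_B$ and $S/(bH)$ lie in $\mathcal L$. From (3.1) we obtain $\nu\le|S|\le1.03\nu$ and
$$|\chi(S)|\le e^{-\nu/4H},\qquad|\chi'(S)|\le H^{-1}e^{-\nu/4H},\qquad|\arg\chi(S)|\le\tfrac15\ \text{ if }|S|\le\tfrac H{10}. \tag{4.2}$$

We claim that $\Sigma=\sum_B|S_B|^2G(|S_B|)$ satisfies
$$\Sigma\le2.03\,\nu\ \text{ if }\nu\le4nH,\qquad\text{and always}\quad e^{-\nu/4H}\,\Sigma\le3\nu. \tag{4.3}$$
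This is a form of the Johnson bound. By (3.1), the vector $a/\sqrt s$ has squared norm at most $\nu$, and $S_B$ is its inner product with the unit vector $1_B/\sqrt s$. In particular $|S_B|^2\le\nu$.

Suppose that $\nu\le4nH$, so that $\beta\nu\le\tau^2/32$. Let $\mathcal A$ consist of the blocks with $|S_B|\ge\tau/4$, and let $X=\sum_{B\in\mathcal A}|S_B|^2$. The Gram matrix of the corresponding unit vectors has norm at most $1+\beta|\mathcal A|$. Therefore
$$X\le\nu+\beta\nu|\mathcal A|\le\nu+X/2,$$
and $X\le2\nu$. The remaining blocks contribute at most $1.01\cdot2^n4^{-n}\nu$ to $\Sigma$. This proves (4.3) for $\nu\le4nH$. For $\nu>4nH$ we use $\Sigma\le1.01\cdot2^n\nu$ and $e^{-\nu/4H}\le e^{-n}$.

We now prove monotonicity. We have
$$s\,\partial_i\Phi=(1+3S^2)+\kappa\chi'(S)\sum_B\theta(S_B)+\kappa\chi(S)\sum_{B\ni i}5S_B^4\,g(S_B).$$
The first term has real part at least $1+2\nu^2$. By (4.1)–(4.3), the second has modulus at most $0.03\nu$. For the third we distinguish two cases.

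* If $|S|>H/10=10\kappa$, its modulus is at most $15\kappa\nu\le1.55\nu^2$.
* If $|S|\le H/10$, every summand with $|S_B|\ge1/(10\kappa)$ has argument at most $6/5<\pi/2$ in absolute value. The other summands have total modulus at most $15\kappa(10\kappa)^{-2}\nu\le0.01\nu$.

In both cases $\operatorname{Re}\partial_i\Phi>0$.

Finally, let $a\in[0,1]^E$. Then $\max(0,1-S/H)\le\chi(S)\le1$. Under the first hypothesis, (4.1) and (4.3) give
$$\sum_B\theta(S_B)\le0.216L^{-1}\cdot2.03\cdot1.11L<0.487,$$
while $S+S^3\le0.0125\kappa$. Under the second hypothesis, either $S\ge\kappa$, or $\chi(S)\ge0.99$ and $\Phi\ge0.99\cdot0.9\,\kappa$. ∎

**Theorem 4.3.** Let $\mathcal D$ be an $(n,s,L)$-design and $\eta=(200LN/s)^{-33}$. There are hyperbolic sections $R_1,R_2\subseteq[0,1]^E$ of size $(NnL)^{O(1)}$ such that, for every block $B$ and every remote set $U$:

1. $1_U\in R_1$, and $u(B)<(1-\eta)s$ for all $u\in R_1$;
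2. $1_B\in R_2$, and $u(E\setminus U)>\eta s$ for all $u\in R_2$.

*Proof.* We apply Theorem 3.2 with $\Lambda=200LN/s$. Note that
$$2N/\Lambda=0.01s/L,\qquad2\Lambda(3\eta)^{1/16}\le2/\Lambda\le0.01 .$$
If $a\in[0,1]^E$ has $a(E\setminus U)\le0.01s/L$ for a remote set $U$, then the first case of Lemma 4.2 applies to $a$.

For the first claim, take $\Psi=\Phi-0.7\kappa$ and $R_1=\{\mathbf 1-v\mid v\in R\}$. The vector equal to $1$ on $U$ and $2/\Lambda$ elsewhere has $\Psi\le-0.2\kappa$, so $1_U\in R_1$. Suppose that $v\in R$ has $v(B)\le\eta s$. By concavity of $x^{1/16}$, the vector $a$ given by Theorem 3.2 has
$$S_B\ge1-2\Lambda(3\eta)^{1/16}\ge0.99 .$$
Then $\Psi(a)>0$, a contradiction.

For the second claim, take the monotone polynomial $\Psi(a)=0.7\kappa-\Phi(\mathbf 1-a)$ and $R_2=R$. Since $\Phi((1-2/\Lambda)1_B)\ge0.89\kappa$, we have $1_B\in R_2$. Suppose that $v\in R$ has $v(E\setminus U)\le\eta s$. By concavity, the vector $a$ given by Theorem 3.2 satisfies
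$$(\mathbf 1-a)(E\setminus U)\le2\Lambda N(3\eta)^{1/16}\le0.01s/L .$$
Again $\Psi(a)>0$, a contradiction. ∎

## 5. A lower bound for semidefinite lifts

For a function $g$ on $\{\pm1\}^M$, let $g_j$ be its Fourier part of degree $j$, and put $T_zg=\sum_jz^jg_j$. For $z\in[-1,1]$, the operator $T_z$ averages over independent sign flips of probability $(1-z)/2$. For matrix-valued $g$, we write $\|g\|_p$ for the $L_p$ norm of the Frobenius norm $\|g(x)\|_F$ under the uniform measure.

**Lemma 5.1.** Let $g$ take real symmetric values, with $\|g\|_\infty\le1$. Let $0<\rho<1$ and $0<\vartheta\le(1-\rho)^2/2$. For every integer $D\ge1$ there is a real symmetric function $g'$ of degree at most $D$ with $\|T_\rho g-g'\|_4\le e^{-\vartheta D}/\vartheta$.

*Proof.* We have $\|T_zg\|_\infty\le1$ for $z\in[-1,1]$, and $\|T_zg\|_2\le1$ for $|z|=1$. Let $z$ lie in the open upper half-disc. Its harmonic measure $\mu_z$ gives the semicircle mass $\lambda=\frac2\pi\arg\frac{1+z}{1-z}$. The function $z\mapsto\log\|T_zg(x)\|_F$ is subharmonic, so Jensen's inequality gives
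$$\|T_zg(x)\|_F^{2/\lambda}\le\frac1\lambda\int_{|\zeta|=1}\|T_\zeta g(x)\|_F^2\,d\mu_z(\zeta).$$
Averaging over $x$, and using symmetry for the lower half-disc, we get $\|T_zg\|_4\le1$ whenever $|\arg\frac{1+z}{1-z}|\le\pi/4$.

The map $\varphi(w)=w/(1+\sqrt{1-w^2})$ sends the unit disc into this region, because $\frac{1+\varphi}{1-\varphi}=\sqrt{\frac{1+w}{1-w}}$. Expand $T_{\varphi(w)}g=\sum_jb_jw^j$. Each $b_j$ is real symmetric, and has degree at most $j$ since $\varphi(0)=0$. Cauchy's estimate gives $\|b_j\|_4\le1$. Now $\rho=\varphi(w)$ for $w=2\rho/(1+\rho^2)\le1-\vartheta$, and we take $g'=\sum_{j\le D}b_jw^j$. ∎

In the rest of this section, $0<\rho<1$, and $J,D$ are positive integers such that
$$e^{-\vartheta D}/\vartheta\le4^{-J},\qquad\text{where }\vartheta=(1-\rho)^2/(2J^2). \tag{5.1}$$

**Lemma 5.2.** Let $A$ take values in the $r\times r$ matrices, with $0\preceq A\preceq I$. There is a psd-valued function $P$ of degree at most $2D$ with $\|T_\rho A-P\|_2\le5r4^{-J}$.

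*Proof.* Let $\varsigma=\rho^{1/J}\le1-(1-\rho)/J$. Following [12], put $A_0=A$ and
$$X_j=T_\varsigma(A_j^{1/2}),\qquad A_{j+1}=T_\varsigma A_j-X_j^2 .$$
Thus $A_{j+1}(x)$ is the variance of $A_j^{1/2}$ under the noise at $x$. If $0\preceq A_j\preceq4^{-j}I$, then
$$0\preceq A_{j+1}\preceq T_\varsigma\big((A_j^{1/2}-2^{-j-1}I)^2\big)\preceq4^{-j-1}I .$$
So these bounds hold for every $j$. Moreover,
$$T_\rho A=A_J+\sum_{j<J}T_{\varsigma^{J-1-j}}(X_j^2).$$

Since $\|A_j^{1/2}\|_\infty\le2^{-j}\sqrt r$, Lemma 5.1 gives real symmetric $X_j'$ of degree at most $D$ with $\|X_j-X_j'\|_4\le2^{-j}\sqrt r\,4^{-J}$. By the Cauchy–Schwarz inequality, $\|X_j^2-X_j'^2\|_2\le3r4^{-j}4^{-J}$. Take $P=\sum_{j<J}T_{\varsigma^{J-1-j}}(X_j'^2)$. The total error is at most $(4r+\sqrt r)4^{-J}$. ∎

**Theorem 5.3.** Let $\{\phi_f\}$ be a finite family of real functions on $\{\pm1\}^M$, of degree at most $2D$ and with $|\phi_f|\le\Gamma$. Let all of them be nonnegative on a set $\mathcal G$ whose complement has measure $\varepsilon$, where
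$$\Gamma\varepsilon\sum_{j\le2D}\binom Mj\le\frac14 .$$
Suppose there is a random pair $(f,x)$ such that any $4D$ coordinates of $x$ are independent and uniform, and $\mathbb E\,T_\rho\phi_f(x)\le-3/4$. If the matrix $(\phi_f(y))$, $y\in\mathcal G$, has a psd factorization of order $r$, then $r^{5/2}\ge4^J/(10\Gamma)$.

*Proof.* Rescale the factorization as in Proposition 1.2. Put $A(y)=A_y$ on $\mathcal G$ and $A(y)=0$ elsewhere. Let $\Pi$ be the projection onto degree at most $2D$. Then
$$\langle\Pi T_\rho A(x),Z_f\rangle=T_\rho\phi_f(x)-\Pi T_\rho(\phi_f1_{\mathcal G^c})(x).$$
Each Fourier coefficient of $\phi_f1_{\mathcal G^c}$ is at most $\Gamma\varepsilon$ in absolute value. So the left side has expectation at most $-1/2$.

Let $P$ be as in Lemma 5.2, and put $V=\Pi T_\rho A-P=\Pi(T_\rho A-P)$. The function $\|V\|_F^2$ has degree at most $4D$, so its mean at the random point $x$ equals its uniform mean. Hence $\mathbb E\|V(x)\|_F\le5r4^{-J}$. Since $\|Z_f\|_F\le r^{3/2}\Gamma$,
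$$0\le\mathbb E\langle P(x),Z_f\rangle\le-\tfrac12+5r^{5/2}\Gamma4^{-J}.\qquad∎$$

## 6. Application to matroid polytopes

Let $t$ be a large multiple of $100$, and put $q=2^t$ and $k=q^{1/5}$. Take the ground set $E=\mathbb F_q\times\mathbb F_q\times[q^{33}]$, so that $N=q^{35}$. Each polynomial $f\in\mathbb F_q[X]$ of degree less than $k$ defines a block
$$B_f=\{(a,f(a),j)\mid a\in\mathbb F_q,\ j\in[q^{33}]\}$$
of size $s=q^{34}$. Two blocks share at most $sk/q=sk^{-4}$ elements, so the blocks form a $(kt,s,1)$-design $\mathcal D$.

Call $I\subseteq E$ *independent* if $|I|\le1.1s$ and $I$ contains no block. Put $\varrho=\lfloor1.1s\rfloor$. We have $|B\cap B'|\le2(s-1)-\varrho$ for distinct blocks, and $N>\varrho$. By [3], the independent sets therefore form an elementary split matroid, with rank function
$$Z\mapsto\min\Big\{\varrho,\ |Z|,\ \min_B\big(|Z\setminus B|+s-1\big)\Big\}.$$
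By Edmonds' theorem [6], the convex hull of their indicator vectors is
$$P_N=\{u\in[0,1]^E\mid u(E)\le\varrho,\ \ u(B)\le s-1\text{ for all }B\in\mathcal D\}.$$

**Theorem 6.1.** For large $t$, the polytope $P_N$ has a hyperbolic lift of size $N^{O(1)}$. Every semidefinite lift of $P_N$ has order at least $2^{N^{1/700}}$.

*Proof.* For $c\in E$, let $\mathcal D_c$ consist of the blocks avoiding $c$, and let $R_1^c$ be the first section in Theorem 4.3 for $\mathcal D_c$. Here $\eta s=q/200^{33}\ge1$. Put
$$Q_c=\{u\in R_1^c\mid u_c=0,\ u(E)\le\varrho\}.$$
Points of $Q_c$ satisfy $u(B)\le s-1$ for blocks avoiding $c$ by Theorem 4.3, and for the other blocks because $u_c=0$. Thus $Q_c\subseteq P_N$.

Now let $I$ be independent. At most one block meets $I$ in more than $0.59s$ elements, since two would force $|I|>(1.18-\beta)s$. If there is such a block $B$, choose $c\in B\setminus I$. Otherwise choose any $c\notin I$. Then $I$ is remote from $\mathcal D_c$, so $1_I\in Q_c$.

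It follows that $P_N$ is the convex hull of the $N$ sets $Q_c$. As in [1], the system
$$u=\sum_cu^c,\qquad u^c\in\lambda_cQ_c,\qquad\lambda_c\ge0,\qquad\sum_c\lambda_c=1$$
is the required hyperbolic lift.

For the lower bound, we encode field elements in a way that tolerates noise. Let $w=t^5+1$ and $r_0=t/100$. A *cell* is a string of $t$ groups of $w$ signs each. Taking the majority in each group defines a map $\psi$ from cells to $\{\pm1\}^t$, which we identify with $\mathbb F_q$. Its fibers have equal size. For a cell $y$, let
$$\operatorname{List}(y)=\{\psi(x)\mid x\text{ differs from }y\text{ in at most }r_0\text{ signs}\}.$$
Every list has at most $\sum_{j\le r_0}\binom tj\le q^{0.1}$ elements. The majority of a group can change only if its sum is at most $2r_0$ in absolute value. For a uniform cell this has probability at most $t/\sqrt w\le t^{-3/2}$, independently across groups. Hence
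$$\mathbb E|\operatorname{List}(y)|\le(1+t^{-3/2})^t\le1.05 .$$
By symmetry, a given field element lies in the list with probability at most $2/q$.

Let $M=qtw$, and view $y\in\{\pm1\}^M$ as a family of cells $y_a$, $a\in\mathbb F_q$. Define
$$I(y)=\{(a,\alpha,j)\in E\mid\alpha\in\operatorname{List}(y_a)\},\qquad\phi_f(y)=|B_f\setminus I(y)|-1 .$$
Each $\phi_f$ has degree at most $tw$, and $|\phi_f|\le s$. Let $\mathcal G$ be the set of $y$ for which $I(y)$ is independent. On $\mathcal G$, the number $\phi_f(y)$ is the slack of the inequality $u(B_f)\le s-1$ at $1_{I(y)}$. Hoeffding's inequality and a union bound over the blocks give
$$\varepsilon\le e^{-q^{0.8}/200}+q^k(2/q)^q\le e^{-q^{0.7}} .$$

Choose $f$ uniformly, and then choose the cells $x_a$ independently and uniformly from $\psi^{-1}(f(a))$. Any $k$ coordinates of $x$ are independent and uniform. Put $\rho=1-2/(tw)$, so that each sign is flipped with probability $1/(tw)$. A cell suffers more than $r_0$ flips with probability at most $1/r_0!$, and otherwise its list contains $f(a)$. Thus, for large $t$,
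$$T_\rho\phi_f(x)\le s/r_0!-1\le-3/4 .$$

Take $D=k/4$, $J=\lceil k^{0.3}\rceil$ and $\Gamma=s$. Then $\vartheta D\ge k^{0.35}$, so (5.1) holds. Also $\Gamma\sum_{j\le2D}\binom Mj\le e^{O(kt)}$, so the condition on $\varepsilon$ holds. By Proposition 1.2 and Theorem 5.3, a semidefinite lift of order $r$ satisfies $(r+1)^{5/2}\ge4^J/(10s)$. Hence $r\ge2^{k^{1/4}}=2^{N^{1/700}}$. ∎

In particular, the hyperbolicity cone in this lift has polynomial size but no semidefinite lift of order below $2^{N^{1/700}}$.

## 7. Application to the nearest codeword problem

Let $\mathcal C\subseteq\{0,1\}^m$ be a code. For a word $w\in\{0,1\}^m$, the function $x\mapsto\|x-w\|_1$ is affine on $[0,1]^m$. Minimizing it over a convex set containing $\mathcal C$ gives a lower bound on the distance from $w$ to the code.

We call a convex set $Q$ with $\mathcal C\subseteq Q\subseteq[0,1]^m$ a *$(\delta,\gamma)$-relaxation* if this minimum is at least $\gamma m$ for every word at distance at least $\delta m/4$ from $\mathcal C$.

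**Theorem 7.1.** Fix $0<\delta<1/2$. Let $m$ be large, and let $\mathcal C$ have minimum distance at least $\delta m$.

1. For some $\gamma>0$ depending only on $\delta$, the code has a $(\delta,\gamma)$-relaxation with a hyperbolic lift of size $m^{O(\log m)}$.
2. Suppose also that $\mathcal C$ is linear with dual distance at least $\delta m$. For every fixed $0<\gamma<1$, all semidefinite lifts of $(\delta,\gamma)$-relaxations have order $2^{\Omega(m^{1/3})}$.

For $\delta=1/10$, a random linear code of rate $1/2$ satisfies both hypotheses with high probability.

*Proof.* Let $H_2$ be the binary entropy. Fix $0<\lambda\le\delta/8$ with $2^{H_2(\lambda)}\le e^{\delta/20}$, and put
$$t=\lceil6\delta^{-1}\ln m\rceil,\qquad L=e^{\delta t/20},\qquad E=[m]^t\times\{0,1\}^t,\qquad s=m^t .$$
For a tuple $\mathbf j$ of indices, let $c_{\mathbf j}$ be the corresponding tuple of bits of $c$. Each codeword defines a block $B_c=\{(\mathbf j,c_{\mathbf j})\mid\mathbf j\in[m]^t\}$. Two blocks share at most $e^{-\delta t}s$ elements, and $e^{-\delta t}L^9\le m^{-3.3}$. So the blocks form an $(m,s,L)$-design.

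For a word $w$ at distance at least $\delta m/4$ from $\mathcal C$, let
$$U_w=\{(\mathbf j,\alpha)\in E\mid\alpha\text{ differs from }w_{\mathbf j}\text{ in at most }\lambda t\text{ places}\}.$$
Then $|U_w|\le Ls$, and the Chernoff bound gives $|U_w\cap B_c|\le e^{-\delta t/32}s$. Hence $U_w$ is remote. Let $R_2$ be the second section in Theorem 4.3. Here $\eta=(200L2^t)^{-33}\ge2^{-100t}$.

We amplify this small margin by conditioning, as in the Sherali–Adams hierarchy [21]. Fix an integer $A$ with $(2/A)^\lambda\le2^{-102}$, and put $\ell=At$ and $\gamma=1/(2A)$. Let $Q$ consist of the $x\in[0,1]^m$ for which there are probability distributions $\pi_{\mathbf j}$ on $\{0,1\}^{\ell+t}$, one for each $\mathbf j\in[m]^{\ell+t}$, with the following properties.

* The family is invariant under simultaneous permutations of indices and bits.
* Under $\pi_{\mathbf j}$, the first bit equals $1$ with probability $x_{j_1}$.
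* The marginal of $\pi_{(\mathbf i,\mathbf j)}$ on the first $\ell$ bits depends only on $\mathbf i\in[m]^\ell$. Denote it by $\pi_{\mathbf i}$.
* For all $\mathbf i\in[m]^\ell$ and $\alpha\in\{0,1\}^\ell$, the vector $\big(\pi_{(\mathbf i,\mathbf j)}(\alpha,\alpha')\big)_{(\mathbf j,\alpha')\in E}$ lies in $\pi_{\mathbf i}(\alpha)R_2$.

This is a hyperbolic lift of size $m^{O(t)}$. Each codeword $c$ lies in $Q$, as one sees by taking $\pi_{\mathbf j}$ to be the point mass at $c_{\mathbf j}$.

Suppose that $x\in Q$ has $\|x-w\|_1<\gamma m$, with $w$ as above. Choose $\mathbf j\in[m]^{\ell+t}$ uniformly, draw bits from $\pi_{\mathbf j}$, and mark the positions where they disagree with $w_{\mathbf j}$. The marks are exchangeable, and each position is marked with probability less than $\gamma$.

Let $\mathcal A$ be the event that at most $2\gamma\ell=t$ of the first $\ell$ positions are marked. By Markov's inequality, $\Pr(\mathcal A)\ge1/2$. Let $\mathcal F$ be the event that more than $\lambda t$ of the last $t$ positions are marked. Given the first $\ell$ indices and bits, $\mathcal F$ has probability $u(E\setminus U_w)/s$ for some $u\in R_2$. This exceeds $\eta$, so
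$$\Pr(\mathcal A\cap\mathcal F)\ge\eta/2\ge2^{-100t-1}.$$

On the other hand, $\mathcal A$ implies that at most $2t$ positions are marked in total. Given that total, the marked set is uniformly random. A fixed set of $j$ positions is then entirely marked with probability at most $(2/A)^j$. A union bound over subsets of the last $t$ positions gives
$$\Pr(\mathcal A\cap\mathcal F)\le2^t(2/A)^{\lambda t}\le2^{-101t}.$$
This contradiction proves the first claim.

For the second claim, identify bits with signs. Let $\phi_c(w)=\|c-w\|_1-\gamma m$ for $c\in\mathcal C$, so that we may take $\Gamma=m$. Let $\mathcal G$ be the set of words at distance at least $\delta m/4$ from $\mathcal C$. A semidefinite lift of order $r$ gives a psd factorization of order $r+1$ of $(\phi_c(w))$, $w\in\mathcal G$.

Hamming balls of radius less than $\delta m/2$ around the codewords are disjoint. Therefore
$$\varepsilon\le2^{-(H_2(\delta/2)-H_2(\delta/4)-o(1))m}.$$
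Take $D=\lfloor c_1m\rfloor$, with $c_1>0$ small enough that the condition on $\varepsilon$ holds and $4D<\delta m$. Any $4D$ coordinates of a uniform codeword $c$ are then independent and uniform. For $\rho=1-\gamma$ we have $T_\rho\phi_c(c)=-\gamma m/2\le-3/4$. Finally, (5.1) holds for $J=\lfloor c_2m^{1/3}\rfloor$ with a small constant $c_2>0$. Theorem 5.3 completes the proof. ∎

## 8. Discussion

We have shown that hyperbolic formulations can be exponentially smaller than semidefinite ones for explicit combinatorial problems, both exactly and approximately. The construction allows a polynomial of small degree to take account of exponentially many constraints, provided that few of them are significant at any one point. We have not tried to optimize the exponents.

Our results concern the size of formulations. The hyperbolic polynomials are given by explicit formulas, but these contain one term for each block, and we do not claim that they can be evaluated in polynomial time. The algorithmic form of the question in [18] therefore remains open. We also do not know whether the size in Theorem 7.1 can be made polynomial. Nor do we know whether similar relaxations exist for problems such as Max-3SAT, whose solutions are not well separated from one another.
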